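# Bayesian Optimal Stopping: Philosophers in Fully Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Bayesian optimal stopping, a hidden world drawn from a known prior generates $n$ observations, and one observation must be accepted online. AmaniHamedani, Aouad, Işık, Kesselheim and Saberi (2026) approximate the Bayes-optimal policy within $1-\varepsilon$ in a running time whose exponent grows with $1/\varepsilon+\log^* n$. We give a fully polynomial randomized approximation scheme under the same oracles, for arbitrarily correlated observations. It follows from a general result: every stopping problem with rewards in $[0,1]$ and a conditional simulator can be solved to additive error $\varepsilon$ in time $n\cdot\mathrm{poly}(1/\varepsilon)$. The previous bound, due to Chen and Goldberg, was $\exp(O(\varepsilon^{-2}))\,n^{O(1/\varepsilon)}$. We also show that a polynomial dependence on $\log(1/\varepsilon)$ is #P-hard to achieve, and we determine the exact competitive ratio for conditionally independent observations.

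## 1. Introduction

An online algorithm that is uncertain about its input distribution can learn while it decides. The best way to do so is described by a dynamic program over all histories, which is usually far too large to solve. This paper shows that, for optimal stopping, it can be approximated in fully polynomial time.

**Bayesian setup.** We use the model of AmaniHamedani et al. (2026), cited below as [AAIKS]. One of $K$ worlds is drawn from a known prior and generates $X_1,\dots,X_n$, with values in a set of size $m$. Given the world, the observations are independent and identically distributed (IID), independent (NON-IID), or arbitrary (CORREL). The benchmarks are the optimal online policy, or *philosopher*, with expected reward $\mathsf{ON}$, and the *prophet*, with expected reward $\mathsf{OFF}=\mathbb E[\max_tX_t]$.

**Research questions.** The scheme of [AAIKS] runs in time $\mathrm{poly}(Kmn^{1/\varepsilon+\log^*n}(1/\varepsilon)^{1/\varepsilon^2})$. It is a PTAS in the IID model, but not in the other two when $K$ is unbounded. For those models, its authors leave even a polynomial-time constant-factor approximation open. They ask whether the problem is APX-hard, and whether the optimal policy can be computed exactly. We address the following question.

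> *Can the philosopher be approximated in time polynomial in both the input size and $1/\varepsilon$?*

### 1.1 Preview of Our Results

**Theorem 1 (Informal).** *In all three models, a $(1-\varepsilon)$-approximation of $\mathsf{ON}$ runs in time $\mathrm{poly}(K,m,n,1/\varepsilon)$. Replacing $1/\varepsilon$ by $\log(1/\varepsilon)$ is #P-hard, already for NON-IID with $K=2$. Against $\mathsf{OFF}$, the optimal NON-IID ratio is $1/\min\{n,2K\}$.*

In the table, $B$ is an absolute constant.

| Setting | Previous running time | This paper |
|---|---|---|
| IID | PTAS, exponential in $1/\varepsilon^2$ | $O(Kmn\,\varepsilon^{-B})$ |
| NON-IID | exponent $O(1/\varepsilon+\log^*\min\{n,2K\})$ | $O(Kmn\,(\min\{n,2K\}/\varepsilon)^B)$ |
| CORREL | exponent $O(1/\varepsilon+\log^*n)$ | $O(mn\,(n/\varepsilon)^B)$ |
| Rewards in $[0,1]$, simulator only, additive error | $\exp(O(\varepsilon^{-2}))\,n^{O(1/\varepsilon)}$ | $O(n\,\varepsilon^{-B})$ |

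Our value of $B$ is enormous, so these results concern complexity and do not give a practical method.

### 1.2 Our Techniques and Contributions

Earlier schemes nest about $1/\varepsilon$ conditional expectations and pay a factor $\mathrm{poly}(n)$ for each. We instead turn a rough estimator of the value function into a better one, using three ideas.

**Thinning.** We keep each stopping opportunity with a probability that reflects how likely it is to be the last one at its reward level. If rewards have size $\rho$, then $O((\rho/\varepsilon)^2)$ opportunities suffice for accuracy $\varepsilon$, whatever the horizon.

**Shrinking.** From a rough estimator we build a supermartingale close to the value function. Subtracting it makes the rewards much smaller, and its drift is simulated by a random forced stop. The rough estimator's error matters only when a forced stop interrupts the optimal policy. This is rare, so the transformation is more accurate than the estimator used to build it.

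**Recursion on accuracy.** We alternate the two operations until $\rho=O(\varepsilon)$, when brute force has constant cost. Every rough estimate comes from a recursive call on the *original* problem. A call at accuracy $\varepsilon R$ is made only $\mathrm{poly}(R)$ times, which yields a polynomial total.

### 1.3 Related Literature

**Prophet and philosopher inequalities.** The closest work is [AAIKS]. We take from it the model, the oracles, the baseline competitive ratios, and the change of measure in Section 3.5. It also notes an FPTAS for IID and NON-IID when $K=O(1)$. Fischer and Schewior (2026) study the IID competitive ratio as a function of $K$, a question we do not treat.

**Stochastic control.** Chen and Goldberg (2026) gave the earlier bound in the last row of the table. Subtracting a martingale from the rewards goes back to Rogers (2002) and Haugh and Kogan (2004), and Chen and Glasserman (2007) iterate such duals.

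Using many coarse estimates and few fine ones is the principle of multilevel Monte Carlo (Giles 2008). See Beck et al. (2020) for nested expectations and Zhou et al. (2021) for stopping. Recentering at an approximate value function also appears in variance-reduced value iteration (Sidford et al. 2018). Our thinning probabilities are reminiscent of the last-success problem of Bruss (2000). Our base case is the random tree of Broadie and Glasserman (1997) and Kearns et al. (2002).

## 2. Problem Formulation and Preliminaries

### 2.1 Bayesian Optimal Stopping

Observations are nonnegative, and $r(\mathcal A)$ denotes the expected reward of an algorithm $\mathcal A$.

**Information access model.** As in [AAIKS], two oracles take a history $h=(X_1,\dots,X_t)$ and return
$$\Pr[X_{t+1}=v\mid h]\qquad\text{and}\qquad Z(h)=\mathbb E\big[\max\nolimits_jX_j\mid h\big].$$
Oracle calls, random draws and arithmetic operations have unit cost. In the IID and NON-IID models, the oracles can be built from the mass functions. Each call then takes time $O(K)$, after $O(Kmn)$ preprocessing [AAIKS, Appendix A.2].

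**Benchmarks.** The baseline algorithms in [AAIKS, Section 3.1] show that $\mathsf{OFF}\le\beta\cdot\mathsf{ON}$, where
$$\beta=3\ \text{ (IID)},\qquad\beta=\min\{n,2K\}\ \text{ (NON-IID)},\qquad\beta=n\ \text{ (CORREL)}.$$

### 2.2 Stopping Systems

States carry a time in $\{1,\dots,n\}$, so backward induction over states is valid.

**Definition.** A *stopping system* $\Sigma$ of *radius* $\rho$ consists of two randomized procedures.

- $\mathrm{Reward}(s)$ returns a number in $[-\rho,\rho]$. Its mean $x(s)$ is the reward for stopping at $s$.
- $\mathrm{Step}(s)$ either moves to a state with a later time, or ends the run with a payoff in $[-\rho,\rho]$.

Let $P$ be the substochastic kernel of the moves, and let $f(s)=\mathbb E[\text{payoff}\cdot\mathbb 1\{\text{the step ends the run}\}]$. Define
$$Cv=f+Pv,\qquad G=\sum_{k\ge0}P^k,\qquad V=\max\{x,CV\}.$$
Thus $V$ is the optimal value function, and $|V|\le\rho$. The quantity $Gv(s)$ is the expected sum of $v$ along a run from $s$. The system has *length* $N$ if $G\mathbf 1\le N$, where $N\ge1$ is an integer.

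Inequalities between functions hold at every state. A procedure *estimates $v$ with error $g$* if its root-mean-square error is at most $g$ at every state. Each call uses fresh randomness. Hence an expected number $a$ of calls, each of expected cost at most $b$ at every state, has expected cost at most $ab$.

## 3. Approximation Algorithms

Our main result is the following.

**Theorem 2.** *There is an absolute constant $B$ such that, for every $\varepsilon\in(0,1)$, a randomized online algorithm achieves $r(\mathcal A)\ge(1-\varepsilon)\mathsf{ON}$ in the CORREL model. It uses $O(mn(\beta/\varepsilon)^B)$ oracle calls and operations in the worst case, for any known $\beta$ with $\mathsf{OFF}\le\beta\cdot\mathsf{ON}$. In the IID and NON-IID models, it runs in time $O(Kmn(\beta/\varepsilon)^B)$ given the mass functions.*

We derive it from a statement that needs only a simulator.

**Theorem 3.** *Consider an adapted process with $n$ observable rewards in $[0,1]$, and a simulator that samples the next step from any history. For every $\varepsilon\in(0,1)$, a randomized online algorithm earns at least the optimal stopping value minus $\varepsilon$, using $O(n\varepsilon^{-B})$ simulator calls and operations in the worst case.*

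The core of both theorems is an estimator for the value function.

**Proposition 4.** *There is an absolute constant $B_0$ with the following property. For every system of radius $1$ and length $N$, and every $\varepsilon\in(0,1)$, a procedure $\mathrm{Est}_\varepsilon$ estimates $V$ with error $\varepsilon$ at expected cost $O(N^6\varepsilon^{-B_0})$.*

Sections 3.1–3.3 develop the transformations, and Section 3.4 proves Proposition 4. Section 3.5 deduces the two theorems. Section 3.6 shows that the dependence on $\varepsilon$ cannot be made polylogarithmic.

### 3.1 Warm-up: Thinning the Stopping Opportunities

Suppose that each visited state $s$ is *kept* independently with probability $q(s)$. Define $Qv$ by
$$Qv=qv+(1-q)\,CQv.$$
This is the expectation of $v$ at the first kept state, counting the initial one, with the final payoff used if no state is kept. The operator $Q$ is monotone and does not increase uniform distances.

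The *thinned system* $\Sigma^q$ has the same Reward procedure as $\Sigma$. Its Step runs $\Sigma$ until the next kept state or the end. Its value is therefore $V^q=\max\{x,CQV^q\}$.

**Lemma 5.** *Let $\Sigma$ have radius $\rho$ and length $N$, and let $d\ge1$ be an integer. There is a coin $\mathrm{Keep}(s)$, using $O(d^5N^5)$ calls in expectation, whose success probability $q(s)$ satisfies*
$$Gq\le2d^2+1,\qquad V-\frac{5\rho}d\le V^q\le V,\qquad V-\frac{5\rho}d\le QV\le V.$$
*In particular, $\Sigma^q$ has length $2d^2+2$.*

**Proof.** *Step 1: the coin.* Consider a full run $s_0=s,\dots,s_{L-1}$. Put $Y_k=x(s_k)$ for $k<L$, and let $Y_L$ be the final payoff. With $\eta=\rho/d$, define for $k<L$
$$D_k=\min\Big\{1,\ \frac{(Y_k-\max_{j>k}Y_j)_+}{\eta}\Big\},\qquad b(s)=\mathbb E_s[D_0].$$
The numerators are the decrements of the suffix maximum, so they sum to at most $2\rho$. Hence $Gb\le2d$.

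A *trial* simulates a run and replaces each $Y_k$, $k<L$, by the average of $d^4N^4$ Reward calls. It succeeds with probability equal to the resulting estimate of $D_0$. The expected sum of the absolute errors in the $Y_k$ is at most $N\rho/(d^2N^2)$. So the success probability $\tilde b$ of a trial satisfies $|\tilde b-b|\le1/(dN)$.

Keep succeeds if at least one of $d$ independent trials does. Then $q=1-(1-\tilde b)^d$, and thus $d\tilde b(1-q)\le q\le d\tilde b$. It follows that
$$Gq\le2d^2+1,\qquad(1-q)b\le\frac qd+\frac1{dN}.\tag{1}$$

*Step 2: the loss.* Let $U=QV^q$. It satisfies $U=q\max\{x,CU\}+(1-q)CU$, so it is the optimal value when stopping is allowed only at kept states. We have $U\le V^q\le V$. Since $CV\le V$, we also have $U\le QV\le V$. It remains to show that $U\ge V-5\rho/d$.

Let $\tau$ be an optimal stopping time for $\Sigma$, with $\tau=L$ if it never stops. Call $k$ *eligible* if $\tau\le k<L$ and $Y_k\ge Y_\tau-\eta$. Stop at the first eligible index that is kept, and otherwise take $Y_L$. This earns at least $Y_\tau-\eta$ outside the event
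$$\mathcal F=\{\text{no eligible index is kept, and }Y_L<Y_\tau-\eta\}.$$

On $\mathcal F$, the suffix maximum falls from at least $Y_\tau$ to below $Y_\tau-\eta$. Every decrement from time $\tau$ on that starts at height at least $Y_\tau-\eta$ occurs at an eligible index. Therefore $\sum_{k\text{ eligible}}D_k\ge1$ on $\mathcal F$.

Let $E_k$ be the event that $k$ is eligible and no earlier eligible index was kept. It is determined by the run up to $s_k$ and the earlier coins. Given these, the coin at $s_k$ and the future run are independent. By (1),
$$\Pr[\mathcal F]\le\mathbb E\sum_k\mathbb 1_{E_k}(1-q(s_k))\,b(s_k)\le\frac1d\,\mathbb E\sum_k\mathbb 1_{E_k}q(s_k)+\frac1d\le\frac2d.$$
The last step holds because $\mathbb E\sum_k\mathbb 1_{E_k}q(s_k)$ is the probability that some eligible index is kept. The total loss is at most $\eta+2\rho\cdot2/d=5\rho/d$. ∎

### 3.2 Supermartingales from Rough Estimates

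Suppose that a procedure $\mathrm{Guess}$ estimates $V$ with error $g$. Its mean $\bar V$ satisfies $|\bar V-V|\le g$, but need not be a supermartingale. We repair this by consulting it only at kept states and adding a small bonus for each of them.

**Lemma 6.** *In the setting of Lemma 5, suppose that $5\rho/d+g(4d^2+3)\le\gamma\le\rho$, and define*
$$S=Q\bar V+2g\,Gq,\qquad\lambda=S-CS.$$
*Then $\lambda\ge0$ and $|S-V|\le\gamma$. Moreover, $S$ and $\lambda$ have unbiased estimators $\hat S$ and $\hat\lambda$ with $L^2$ norms at most $3\rho$ and $6\rho$. Each uses at most two Guess calls and $\mathrm{poly}(d,N)$ other calls in expectation.*

**Proof.** The definitions give $\lambda=q(\bar V-CQ\bar V+2g)$. This is nonnegative because
$$CQ\bar V\le CQV+g\le CV+g\le V+g\le\bar V+2g.$$
By Lemma 5, $-5\rho/d-g\le S-V\le g+2g(2d^2+1)$. Hence $|S-V|\le\gamma$.

To obtain $\hat S(s)$, simulate a full run from $s$ and toss Keep at every state. Return Guess at the first kept state, or the final payoff if there is none, plus $2g$ times the number $J$ of kept states.

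Put $a=2d^2+1$. The expected number of kept states after any given one is at most $a$, so $\mathbb E[J^2]\le a+2a^2\le4a^2$. Thus
$$\|\hat S\|_2\le\rho+g+4ga\le\rho+2\gamma\le3\rho.$$
For $\hat\lambda(s)$, call $\mathrm{Step}(s)$. Subtract from $\hat S(s)$ either $\hat S$ at the new state or the payoff. ∎

### 3.3 Shrinking the Rewards

The function $V-S$ is small. It is the value of a stopping problem with running cost $\lambda$, but the accumulated cost may be large. We replace that cost by a single penalty $\Lambda$, charged with probability about $\lambda/\Lambda$ per step, which also ends the run.

**Lemma 7.** *In the setting of Lemma 6, let $\Lambda\ge4\gamma$ and $0<\theta\le\rho$. There is a system $\Sigma'$ on the same states, of radius $\Lambda+2\gamma$ and length $N$, whose value $V'$ satisfies*
$$|V-S-V'|\le\frac{4g\gamma}{\Lambda}+3N\theta.$$
*Each call to $\Sigma'$ uses $\mathrm{poly}(d,N,\rho/\theta)$ calls to $\Sigma$ and Guess in expectation.*

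When $\Lambda\gg\gamma$ and $\theta$ is small, this error is far below $g$. That is what allows the recursion to gain accuracy.

**Proof.** *Step 1: an equation for $H=V-S$.* Let
$$u=\max\{x,\bar V-g\},\qquad w=u-S,\qquad\ell=\min\{\lambda,\Lambda\}.$$
Since $x\le u\le V$, we have $V=\max\{u,CV\}$. Since $CV-S=PH-\lambda$, it follows that $H=\max\{w,PH-\lambda\}$. Also $V-u\le2g\le\gamma$, so
$$|H|\le\gamma,\qquad0\le H-w\le2g,\qquad|w|\le2\gamma.$$
Wherever $\lambda>\Lambda$, we have $PH-\Lambda\le-3\gamma\le w$. Therefore
$$H=\max\{w,\ PH-\ell\}.\tag{2}$$

*Step 2: the new system.* All averages in this step use $\lceil36\rho^2/\theta^2\rceil$ independent calls.

The procedure $\mathrm{Reward}'(s)$ evaluates $\max\{x,\bar V-g\}-S$ with each of $x,\bar V,S$ replaced by an average, and clips the result to $[-2\gamma,2\gamma]$. The three underlying estimators have standard deviations at most $\rho$, $g$ and $3\rho$. So the mean $x'$ of $\mathrm{Reward}'$ satisfies $|x'-w|\le\theta$.

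The *penalty coin* at $s$ clips an average of $\hat\lambda(s)$ to $[0,\Lambda]$, and succeeds with that value divided by $\Lambda$. Its success probability $\kappa$ satisfies $|\Lambda\kappa-\ell|\le\theta$.

The procedure $\mathrm{Step}'(s)$ calls $\mathrm{Step}(s)$, independently tosses the penalty coin, and acts as follows.

| | Step moves to $s'$ | Step ends the run |
|---|---|---|
| No penalty | move to $s'$ | end with payoff $0$ |
| Penalty | end with payoff $\mathrm{Reward}'(s')-\Lambda$ | end with payoff $-\Lambda$ |

The radius and cost are as claimed. The new move kernel is $(1-\kappa)P\le P$, so the length is still $N$. The new continuation operator is
$$C'v=-\Lambda\kappa+(1-\kappa)Pv+\kappa Px'.$$

*Step 3: upper bound.* We show $V'-H\le\theta+\theta G\mathbf 1$ by backward induction. First, $x'\le w+\theta\le H+\theta$. Next, using $x'\le V'$, equation (2) and the induction hypothesis,
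$$C'V'\le\theta-\ell+PH+P(V'-H)\le H+2\theta+\theta PG\mathbf 1=H+\theta+\theta G\mathbf 1.$$
Since $V'=\max\{x',C'V'\}$, the claim follows.

*Step 4: lower bound.* Define the nonnegative function
$$\Psi=2\theta\,G\mathbf 1+\frac{2g}{\Lambda}(\gamma-H).$$
We show $H-V'\le\theta+\Psi$ by backward induction. Where $H=w$, we have $H-V'\le w-x'\le\theta$. At every other state, $H=PH-\ell$, and so
$$\begin{aligned}
H-V'&\le(\Lambda\kappa-\ell)+(1-\kappa)P(H-V')+\kappa P(H-x')\\
&\le\theta+(1-\kappa)(\theta+P\Psi)+\kappa(\theta+2g)\\
&\le3\theta+P\Psi+\frac{2g}{\Lambda}\,\ell.
\end{aligned}$$
The last line uses $\Lambda\kappa\le\ell+\theta$ and $2g\le\Lambda$. At such a state,
$$\Psi-P\Psi=2\theta+\frac{2g}{\Lambda}\big(\gamma(1-P\mathbf 1)+\ell\big)\ge2\theta+\frac{2g}{\Lambda}\,\ell,$$
which completes the induction. Finally, $\theta+\Psi\le3N\theta+4g\gamma/\Lambda$. ∎

### 3.4 Approximation Scheme via Recursion on the Accuracy

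The recursion ends with brute force, analyzed in Appendix A.1.

**Lemma 8.** *For a system of radius $\rho$ and length $N$, the value can be estimated with error $\delta\rho$ using a number of calls bounded in terms of $N$ and $\delta$ alone.*

Fix a system $\Sigma$ of radius $1$, length $N$ and value $V$, and fix $\varepsilon\in(0,1)$. Let $k_0$ be the least integer with $k_0\ge16$ and $\varepsilon2^{16k_0}\ge1$. While $k_i>16$, set $k_{i+1}=\lceil7k_i/8\rceil$. Let $I$ be the first index with $k_I\le16$, and put $R_i=2^{k_i}$.

For $i<I$ we have $k_{i+1}\le15k_i/16$. Consequently,
$$\sum_{i<I}\frac1{R_i}\le2^{-16},\qquad\prod_{i\le j<I}R_j\le R_i^{16}.\tag{3}$$
The minimality of $k_0$ gives $R_0\le2^{16}/\varepsilon$, and $2\varepsilon\le\varepsilon R_i<1$ for $i<I$. We may therefore define $\mathrm{Est}_\varepsilon$ by induction on $\lceil\log_2(1/\varepsilon)\rceil$.

Steps 1 and 2 below only define procedures. All sampling is triggered by Step 3.

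**Algorithm 1: the estimator $\mathrm{Est}_\varepsilon(s)$.**

1. Let $\Sigma_0$ be $\Sigma$ thinned with $d=\lceil20/\varepsilon\rceil$. Let the *offset procedure* $O_0$ return $0$.
2. For $i=0,\dots,I-1$, write $R=R_i$ and do the following.
   - Define $\mathrm{Guess}_i=\mathrm{Est}_{\varepsilon R}-O_i$, where the recursive call is made on the original system $\Sigma$.
   - Apply Lemmas 6 and 7 to $\Sigma_i$, taking its length to be $R^{40}$, with
   $$\rho=\varepsilon R^{16},\quad g=2\varepsilon R,\quad d=R^4,\quad\gamma=6\varepsilon R^{12},\quad\Lambda=\tfrac12\varepsilon R^{14},\quad\theta=\varepsilon R^{-41}.$$
   Call the resulting supermartingale $S_i$ and the resulting system $\Sigma_i'$.
   - Let $\Sigma_{i+1}$ be $\Sigma_i'$ thinned with $d=R^{15}$.
   - Let $O_{i+1}$ return a call to $O_i$ plus the average of $9R^{34}$ calls to $\hat S_i$.
3. Return $O_I(s)$ plus the estimate from Lemma 8 for the value of $\Sigma_I$ at $s$, with $\delta=2^{-257}$.

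**Proof of Proposition 4.**

*Accuracy.* Let $V_i$ be the value of $\Sigma_i$. We claim that $\Sigma_i$ has radius $\varepsilon R_i^{16}$ and length $R_i^{40}$, and that at every state
$$\|O_i+V_i-V\|_2\le\frac\varepsilon4+105\,\varepsilon\sum_{j<i}\frac1{R_j}\le\frac\varepsilon2.\tag{4}$$
The second inequality follows from (3). For $i=0$, the claim follows from Lemma 5, because $1\le\varepsilon R_0^{16}$ and $2\lceil20/\varepsilon\rceil^2+2\le884R_0^{32}\le R_0^{40}$.

Assume the claim for some $i<I$, so that $R=R_i\ge2^{17}$. By (4) and the induction on accuracy, $\mathrm{Guess}_i$ estimates $V_i$ with error $\varepsilon R+\varepsilon/2\le g$. The remaining hypotheses of Lemmas 6 and 7 hold because
$$5\varepsilon R^{12}+2\varepsilon R(4R^8+3)\le\gamma\le\rho,\qquad\Lambda\ge4\gamma.$$

The system $\Sigma_i'$ has radius $\Lambda+2\gamma\le\varepsilon R^{14}$. Its value differs from $V_i-S_i$ by at most
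$$\frac{4g\gamma}\Lambda+3R^{40}\theta=\frac{96\varepsilon}R+\frac{3\varepsilon}R.$$
Thinning changes the value by at most $5\varepsilon/R$ more. The average added to $O_i$ estimates $S_i$ with error $3\rho/(3R^{17})=\varepsilon/R$. These errors total $105\varepsilon/R$, which proves (4) for $i+1$.

Since $R_{i+1}\ge R^{7/8}$, the new radius is at most $\varepsilon R^{14}\le\varepsilon R_{i+1}^{16}$. The new length is at most $2R^{30}+2\le R^{35}\le R_{i+1}^{40}$. This proves the claim.

The last system $\Sigma_I$ has radius $2^{256}\varepsilon$ and length $2^{640}$. Hence Step 3 estimates $V_I$ with error $\varepsilon/2$, using a number of calls bounded by an absolute constant. Together with (4), the total error is at most $\varepsilon$.

*Running time.* Let $F(\varepsilon)$ be the supremum over states of the expected cost of $\mathrm{Est}_\varepsilon$. Let $T_i\ge1$ be the corresponding supremum for one call to $\Sigma_i$ or $O_i$. Lemma 5 gives $T_0=O(N^6\varepsilon^{-5})$.

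In round $i$, the length of $\Sigma_i$, both thinning parameters, the ratio $\rho/\theta$ and the sample size for the offset are bounded by fixed powers of $R_i$. So there are absolute constants $c$ and $c_0$ with
$$T_{i+1}\le R_i^{c}\big(T_i+F(\varepsilon R_i)\big),\qquad F(\varepsilon)\le c_0T_I.$$
Unrolling with (3) gives, for an absolute constant $c_1$,
$$F(\varepsilon)\le c_1N^6\varepsilon^{-16c-5}+c_0\sum_{i<I}R_i^{16c}F(\varepsilon R_i).\tag{5}$$
Choose $B_0\ge16c+5$ so large that $c_0\sum_{k\ge17}2^{k(16c-B_0)}\le1/2$. The $R_i$ with $i<I$ are distinct powers of two, each at least $2^{17}$. Induction in (5) therefore yields $F(\varepsilon)\le2c_1N^6\varepsilon^{-B_0}$. ∎

### 3.5 Completing the Proofs of Theorems 2 and 3

**Proof of Theorem 3.** Let $d=\lceil24/\varepsilon\rceil$, and round all rewards down to multiples of $1/d$. Histories form a system of radius $1$ and length $n$, in which the step from time $n$ ends with the last reward as payoff. Thin this system with parameter $d$. The result $\Sigma^q$ has length $N=2d^2+2$, and rounding and thinning together lose at most $6/d\le\varepsilon/4$.

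*Cost of thinning.* Rewards are now observed exactly, so a trial needs no averaging. They are also multiples of $\eta=1/d$. Hence a trial succeeds exactly when every later reward, including the payoff, is smaller than the current one. It can be abandoned as soon as a reward at least as large appears.

The expected cost of a trial at $s$ is thus proportional to the expected wait for such a reward or for the end. Along any run, the waiting intervals that start at the same reward level are disjoint. There are $d+1$ levels, so the waits sum to at most $(d+1)n$. All Keep tosses along a run therefore cost $O(d^2n)$ in expectation, and so does one step of $\Sigma^q$.

*The policy.* Treat the first observed history as kept, and toss Keep at each later one. The kept histories form a run of $\Sigma^q$. Put $\theta=\varepsilon/(12N)$.

At each kept history, estimate the continuation value in $\Sigma^q$ by averaging $\lceil\theta^{-2}\rceil$ samples. Each sample takes one step of $\Sigma^q$ and returns the payoff, or $\mathrm{Est}_\theta$ for $\Sigma^q$ at the new state. A sample has bias at most $\theta$ and $L^2$ norm at most $2$. So the average has mean absolute error at most $3\theta$. Accept if the current rounded reward is at least this average, and always accept at time $n$.

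A wrong decision costs the gap between the reward and the true continuation value, and it occurs only if the estimation error is at least that gap. By backward induction, the policy loses at most $3\theta N=\varepsilon/4$ relative to the value of $\Sigma^q$.

By Proposition 4, the expected cost of the whole run is at most some $T=n\cdot\mathrm{poly}(1/\varepsilon)$. If the cost reaches $4T/\varepsilon$, accept the current observation. By Markov's inequality, this loses at most $\varepsilon/4$ more and makes the time bound hold in the worst case. ∎

**Proof of Theorem 2.** Assume $\mathsf{OFF}>0$, since otherwise there is nothing to prove. Following [AAIKS], reweight each path by its maximum. On histories with $Z(h)>0$, this gives
$$\Pr\nolimits^*[v\mid h]=\Pr[v\mid h]\,\frac{Z(h,v)}{Z(h)},\qquad\text{so that}\qquad\Pr\nolimits^*[h]=\Pr[h]\,\frac{Z(h)}{\mathsf{OFF}},$$
where $Z(\emptyset)=\mathsf{OFF}$. One step under $\Pr^*$ can be sampled with $O(m)$ oracle calls.

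Define $Y_t=X_t/Z(X_1,\dots,X_t)\in[0,1]$. If a history has $Z(h)=0$, then all present and future rewards vanish, and the algorithm stops. Summing over the history at which a randomized rule $\tau$ stops gives
$$\mathbb E[X_\tau]=\mathsf{OFF}\cdot\mathbb E^*[Y_\tau].$$

Take the rule that Theorem 3 provides for $(Y_t)$ under $\Pr^*$, with accuracy $\varepsilon/\beta$, and run it on the actual observations. By the identity above, it earns at least
$$\mathsf{ON}-\frac\varepsilon\beta\,\mathsf{OFF}\ge(1-\varepsilon)\,\mathsf{ON}.$$
Its time bound holds on every history, so the change of measure does not affect it. Implementing the oracles from the mass functions adds a factor $O(K)$. ∎

### 3.6 Hardness of Exact Optimization

The next proposition, proved in Appendix A.2, also rules out exact optimization in polynomial time.

**Proposition 9.** *Suppose that a randomized algorithm achieves $(1-\varepsilon)\mathsf{ON}$ on all NON-IID instances with $K=2$, in bit complexity polynomial in the input length and $\log(1/\varepsilon)$. Then $\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}$.*

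## 4. Competitive Algorithms

For the NON-IID model, [AAIKS] place the optimal competitive ratio between $1/(2K)$ and $1/K$. Their lower bound is the truth. To see this, we observe that their hard instance for CORREL needs only one world for every two time steps.

**Proposition 10.** *The optimal competitive ratio in the NON-IID model with horizon $n$ and at most $K$ worlds is $1/\min\{n,2K\}$.*

**Proof.** The ratio is attained by the baselines recalled in Section 2.1. For the upper bound, let $L=\min\{n,2K\}$ and $\delta\in(0,1)$. Draw $T\in\{1,\dots,L\}$ with $\Pr[T\ge t]=\delta^{t-1}$ for $t\le L$, and set
$$X_t=\delta^{1-t}\,\mathbb 1\{t\le T\}.$$
Let the world be $\lceil T/2\rceil\le K$. In world $j$, every observation except possibly $X_{2j}$ is deterministic. The observations are therefore conditionally independent.

The process $(X_t)$ is a supermartingale starting at $1$, so $\mathsf{ON}=1$. On the other hand, $\mathsf{OFF}=1+(L-1)(1-\delta)$, which tends to $L$ as $\delta\to0$. ∎

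## 5. Conclusion and Open Questions

The Bayes-optimal stopping policy admits a fully polynomial randomized approximation scheme in all three models, while exact optimization is #P-hard with two worlds. Three questions remain.

- *The exponent.* Our $B$ inherits the cost of brute force on a very large constant-size problem. We do not know the optimal exponent of $1/\varepsilon$ in Theorem 3.
- *Derandomization.* Does the NON-IID model have a deterministic FPTAS when $K$ is part of the input?
- *Several selections.* Do thinning and shrinking extend to selecting $k$ observations, in time polynomial in $k$?

## References

- A. AmaniHamedani, A. Aouad, S. Işık, T. Kesselheim, A. Saberi (2026). Bayesian optimal stopping: Invincible prophets and achievable philosophers. arXiv:2611.26829.
- C. Beck, A. Jentzen, T. Kruse (2020). Nonlinear Monte Carlo methods with polynomial runtime for high-dimensional iterated nested expectations. arXiv:2009.13989.
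- A. Bhattacharyya, S. Gayen, K. S. Meel, D. Myrisiotis, A. Pavan, N. V. Vinodchandran (2023). On approximating total variation distance. *IJCAI*. arXiv:2206.07209.
- M. Broadie, P. Glasserman (1997). Pricing American-style securities using simulation. *J. Economic Dynamics and Control*.
- F. T. Bruss (2000). Sum the odds to one and stop. *Annals of Probability*.
- N. Chen, P. Glasserman (2007). Additive and multiplicative duals for American option pricing. *Finance and Stochastics*.
- Y. Chen, D. A. Goldberg (2026). Polynomial-time algorithm for optimal stopping with fixed accuracy. *Stochastic Systems*. arXiv:1807.02227.
- F. Fischer, K. Schewior (2026). Prophet inequalities for mixtures of i.i.d. random variables. arXiv:2611.34264.
- M. B. Giles (2008). Multilevel Monte Carlo path simulation. *Operations Research*.
- M. B. Haugh, L. Kogan (2004). Pricing American options: A duality approach. *Operations Research*.
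- M. Kearns, Y. Mansour, A. Y. Ng (2002). A sparse sampling algorithm for near-optimal planning in large Markov decision processes. *Machine Learning*.
- L. C. G. Rogers (2002). Monte Carlo valuation of American options. *Mathematical Finance*.
- A. Sidford, M. Wang, X. Wu, Y. Ye (2018). Variance reduced value iteration and faster algorithms for solving Markov decision processes. *SODA*.
- Z. Zhou, G. Wang, J. Blanchet, P. W. Glynn (2021). Unbiased optimal stopping via the MUSE. arXiv:2106.02263.

## Appendix A. Omitted Proofs from Section 3

### A.1 Proof of Lemma 8

Let $V^{(0)}=0$ and $V^{(j+1)}=\max\{x,CV^{(j)}\}$. Then $|V-V^{(j)}|\le\rho P^j\mathbf 1$. The sequence $P^j\mathbf 1$ is nonincreasing and sums to at most $N$, so $|V-V^{(j)}|\le\rho N/j$ for $j\ge1$.

Estimate $V^{(j+1)}(s)$ by the maximum of two averages of $M$ independent samples each. The first averages $\mathrm{Reward}(s)$. Each sample in the second calls $\mathrm{Step}(s)$ and returns the payoff, or a recursive estimate of $V^{(j)}$ at the new state.

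All samples lie in $[-\rho,\rho]$. If $e_j$ is the error at depth $j$, the second average has bias at most $e_j$, and each average has standard deviation at most $\rho/\sqrt M$. Thus $e_0=0$ and $e_{j+1}\le e_j+2\rho/\sqrt M$.

Take depth $j=\lceil2N/\delta\rceil$ and $M=\lceil(4j/\delta)^2\rceil$. The total error is at most $\delta\rho$, and the number of calls is $O(M^j)$. ∎

### A.2 Proof of Proposition 9

Bhattacharyya et al. (2023) prove that it is #P-hard to compute exactly the total variation distance $\Delta$ between two product distributions $\mu_1,\mu_2$ on $\{0,1\}^a$ with rational marginals. Let $D$ be the product of the denominators of all the marginals. Then $D\Delta$ is an integer in $[0,D]$.

For $j\in\{0,\dots,D-1\}$, build an instance with two equally likely worlds.

- The first observation is $2+(j+\tfrac12)/D$.
- The next $a$ observations are drawn from $\mu_1$ in world 1 and from $\mu_2$ in world 2.
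- The following observation equals $2$.
- The last observation equals $4$ in world 1 and $0$ in world 2.

It is never optimal to accept one of the $a$ binary observations. The value of rejecting the first observation is therefore
$$\sum_{z\in\{0,1\}^a}\max\{\mu_1(z)+\mu_2(z),\ 2\mu_1(z)\}=2+\Delta.$$
So accepting the first observation is optimal exactly when $D\Delta\le j$. A wrong first decision loses at least $1/(2D)$, and $\mathsf{ON}\le3$.

With $\varepsilon=1/(18D)$, a $(1-\varepsilon)$-approximation thus makes the wrong first decision with probability at most $1/3$. The quantity $\log(1/\varepsilon)$ is polynomial in the input length. Repetition and binary search over $j$ then compute $\Delta$ in bounded-error polynomial time. ∎
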